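\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\Q}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\numberwithin{equation}{section}

\begin{document}

\title[The smallest rational point on a surface]{The smallest rational point on a surface \\ can be almost exponentially large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct surfaces of bounded degree which have rational points, but only very large ones. If $H$ is the height of the surface, the logarithmic height of its smallest point exceeds $H^{c/(\log\log H)^2}$ in our examples over $\Q(i)$, and exceeds every power of $\log H$ in our examples over $\Q$.
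\end{abstract}

\maketitle

\section{Introduction}
Let $V$ be a variety over a number field $F$, obtained from a fixed system of equations by giving values in $F$ to finitely many parameters. We write $h$ for the absolute logarithmic Weil height of an algebraic number, and for a tuple we take the largest height of an entry. Let $H = H(V)$ be the exponential of the height of the tuple of parameters. If $V(F)$ is not empty, let $m(V)$ be the least height of one of its points.

\begin{defn}
Let $V$ run through the members of a family which have a rational point. We say that the family has
\begin{enumerate}
\item a \emph{polynomial search bound} if $m(V) \ll 1 + \log H$, and
\item a \emph{quasi-polynomial search bound} if $m(V) \ll (1+\log H)^r$ for some fixed $r$.
\end{enumerate}
\end{defn}

Quadrics have polynomial search bounds \cite{cassels, raghavan}; see \cite{masser} for a survey. For integral points it is classical that the smallest solution of a Pell equation can be exponentially large \cite{lagarias}. The same is expected of rational points on curves of genus one, since the conjecture of Birch and Swinnerton-Dyer suggests that the regulator of a curve of rank one is often as large as a power of $H$ (compare \cite{lang}). However, the conjectural formula does not separate the regulator from the order of the Shafarevich--Tate group. The published lower bounds that we know of for curves and surfaces, such as \cite{leboudec, zanoli}, have the size of $\log H$. In large dimension the situation is different: Bhargava and Burungale \cite{bb} have announced that rational solubility is undecidable for quartics in some fixed number of variables, so that this family has no computable search bound.

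In this note we prove unconditionally that almost exponential growth occurs already for surfaces.

\begin{thm}\label{thm_gauss}
There are a constant $c > 0$ and infinitely many triples $(a, A, B)$ of nonzero Gaussian integers for which the surface
\[
V : z^2 = A(u^2 - av^2)^4 + B
\]
has a point over $\Q(i)$, while every such point satisfies
\[
h(u,v,z) \geq H^{c/(\log\log H)^2}\,.
\]
\end{thm}
These surfaces are all twists of $z^2 = (uv)^4 + 1$. Each is an open subset of a smooth projective conic bundle over a curve of genus one, and the proof shows that the compactification has no further rational points.

Over $\Q$ we use conic bundles over the curves $E_D : y^2 = x^3 + Dx$.

\begin{thm}\label{thm_rat}
There are infinitely many quadruples $(D, a, \lambda, R)$, with $D, a, \lambda \in \Q^\times$ and $R \in E_D(\Q)$, for which the conic bundle
\[
V : u^2 - av^2 = \lambda\cdot y(8Q + R), \qquad Q \in E_D,
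\]
has a rational point, while every rational point lies over some $Q \neq \O$ with
\[
h(x(Q)) \geq \exp\left((\log H)^{1/(5\log\log\log H)}\right).
\]
\end{thm}
Note that this bound exceeds every power of $\log H$. Thus surfaces of bounded degree over $\Q$ have no quasi-polynomial search bound. Here too nothing is gained by compactifying, as $y(8Q+R)$ will have no rational zero or pole. We do not reach the bound of Theorem \ref{thm_gauss} over $\Q$, and we prove nothing about curves of genus one themselves.

The difficulty is to show that the conic over some very large point is soluble, as this depends on the prime factors of a very large integer. Soluble fibres of conic bundles over elliptic curves are studied by Berg and Nakahara \cite{bn} and by Bhakta, Loughran, Rydin Myerson and Nakahara \cite{blmn}. They prove in many cases that such fibres are scarce, and the difficulty of lower bounds is discussed in \cite{blmn}. We use complex multiplication. On $E_D$, multiplication by a prime changes a suitable function by a constant times a norm from a quadratic extension. This is an elliptic version of the Aurifeuillian factorization of cyclotomic polynomials, for which see \cite{schinzel}. The small fibres are then excluded by Legendre symbols. Over $\Q$ this step uses reciprocity to find inert primes in an elliptic divisibility sequence, an idea which appears in \cite{cz} and \cite{blmn}. Since every rational point of the base must be accounted for, we also need curves of rank exactly one. We obtain them by combining descent with a linear equation in primes, as in the work of Koymans and Pagano \cite{kp} and Zywina \cite{zywina}.

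Throughout, $K = \Q(i)$, the norm from $K$ to $\Q$ is written $\Nm$, the Hilbert symbol is $(\cdot,\cdot)_p$, and all implied constants are absolute. Section \ref{cm} proves the norm identities. Sections \ref{primes} and \ref{rank} construct the curves of rank one, and Section \ref{examples} writes out the two smallest identities. Theorem \ref{thm_gauss} is proved in Section \ref{split} and Theorem \ref{thm_rat} in Section \ref{inert}.

\section{Complex multiplication}\label{cm}
For $D \in \Q^\times$ let $\O$ be the identity of $E_D$ and let $T = (0,0)$. The ring $\Z[i]$ acts by $i(x,y) = (-x, iy)$, and $\mu \in \Z[i]$ multiplies the invariant differential by $\mu$. We call $\mu$ odd if $\Nm\mu$ is odd; in that case $\mu T = T$. Put
\[
X = -x^2/D\,.
\]
The fibres of this function are the orbits of $\Z[i]^\times$. It takes the value $\infty$ at $\O$, the value $0$ at $T$ and the value $1$ at the other points of order two. It is unramified away from $E_D[2]$, and $X(Q+T) = 1/X(Q)$.

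Over $\Qbar$ there is an isomorphism from $E_D$ to $E_{-1} : y^2 = x^3 - x$ which commutes with $\Z[i]$ and preserves $X$. Hence the values of $X$ at torsion points do not depend on $D$, and the canonical height satisfies
\begin{equation}\label{height}
h(X(Q)) = 4\hat h(Q) + O(1)
\end{equation}
uniformly in $D$ \cite[Thm. VIII.9.3]{aec}. The curve $E_{-1}$ has good reduction at every odd prime, and the above description of $X$ holds on the reduced curve as well.

For odd $d > 1$ let $\Phi_d \in \Q[X]$ be the monic separable polynomial whose roots are the values of $X$ at the points of exact order $d$. For odd $m$ let $\Theta_m \in \Q[X]$ be defined in the same way by the points of $E_D[2m]$ lying in neither $E_D[2]$ nor $E_D[m]$. Then
\begin{equation}\label{ymult}
\frac{y(mQ)}{y(Q)} = \frac{\Theta_m(X(Q))}{m^3\prod_{1 < d \mid m}\Phi_d(X(Q))^3}\,,
\end{equation}
since both sides have the same divisor and take the value $m^{-3}$ at $\O$.

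\begin{prop}\label{norm_inert}
Let $n \equiv 3 \pmod 4$ be prime and let $Q \in E_D(\Q)$ have infinite order. Then $y(-nQ)/y(Q)$ is a norm from $\Q(\sqrt n)$.
\end{prop}
\begin{proof}
Let $\xi$ be a root of $\Theta_n\Phi_n$, so that $\xi = X(U')$ for a point $U'$ of $E_{-1}$ such that $U = 2U'$ has order $n$. We claim that $\sqrt n \in \Q(\xi)$. If $\sigma \in \Gal(\Qbar/\Q)$ fixes $\xi$, then $\sigma U = \epsilon U$ for some $\epsilon \in \Z[i]^\times$. The group $E_{-1}[n]$ is a line over the field $\Z[i]/n$, spanned by $U$. If $\sigma$ fixes $i$, it acts on this line by $\gamma U \mapsto \gamma\epsilon U$, which has determinant $1$ over $\F_n$. Otherwise it acts by $\gamma U \mapsto \overline\gamma\epsilon U$, which has determinant $-1$. By the Weil pairing, $\sigma$ fixes the $n$-th roots of unity in the first case and inverts them in the second. So $\sigma$ either fixes both $i$ and $\sqrt{-n}$ or negates both, and the claim follows.

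Every monic irreducible factor of $\Theta_n\Phi_n$ is therefore the norm of a polynomial over $\Q(\sqrt n)$. As $-n$ is the norm of $\sqrt n$, we conclude by \eqref{ymult}.
\end{proof}

For a split prime the quadratic extension depends on $D$, and this is the source of the stronger bound over $K$.

\begin{prop}\label{norm_split}
Let $\pi \in \Z[i]$ have prime norm $n \equiv 5 \pmod 8$. There is a unit $\epsilon$ with the following property. If $a = \epsilon\pi D$ is not a square in $K$ and $Q \in E_D(K)$ has infinite order, then there are $u, v \in K$ such that
\[
x(\pi Q) = x(Q)\cdot\pi^2(u^2 - av^2)^2\,.
\]
\end{prop}
\begin{proof}
Put $d = (n-1)/4$, which is odd. Let $\xi_1, \dots, \xi_d$ be the values of $X$ at the nonzero points of the kernel of $\pi$, and let $\Pi \in K^\times$ be their product. Comparing divisors and values at $\O$ gives
\[
\frac{x(\pi Q)}{x(Q)} = \rho(X(Q))^2, \qquad\text{where}\qquad \rho(X) = \frac1\pi\prod_{j=1}^d\frac{X - \xi_j^{-1}}{X - \xi_j} \in K(X)\,.
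\]
Since $x$ has a double zero at $T$ and $\pi T = T$, the left side takes the value $\pi^2$ at $T$. Thus $\pi^{-1}\Pi^{-2} = \rho(0) = \pm\pi$, and $\Pi = \epsilon/\pi$ for a unit $\epsilon$.

We claim that $\Pi\xi$ is a square in $K(\xi)$ for each zero or pole $\xi$ of $\rho$. It is enough to treat $\xi = x(U)^2$, where $U \in E_{-1}[\pi]$ is nonzero. The subgroup $\Gamma$ of order $d$ in $(\Z[i]/\pi)^\times$ is a complement to the image of $\Z[i]^\times$. Therefore
\[
\tau = x(U)\prod_{\gamma\in\Gamma}x(\gamma U)
\]
satisfies $\tau^2 = \Pi\xi$. An element of $\Gal(\Qbar/K(\xi))$ multiplies $U$ by a unit, so it multiplies all the $x(\gamma U)$ by the same sign. As $d+1$ is even it fixes $\tau$, which proves the claim.

Now let $f$ be the minimal polynomial over $K$ of a zero or pole $\xi$ of $\rho$, and let $g$ be that of a square root of $\Pi\xi$. By the claim they have the same degree, and so
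\[
\frac{f(X)}{f(0)} = \frac{g(S)g(-S)}{g(0)^2} \qquad\text{whenever } S^2 = \Pi X\,.
\]
Because $-1$ is a square in $K$, the numbers $\Pi X(Q)$ and $a$ differ by a square. Hence $f(X(Q))/f(0)$ is a norm from $K(\sqrt a)$. The same follows for $\rho(X(Q))/\rho(0)$, and so for $\rho(X(Q))/\pi$.
\end{proof}

We will also need some local information about $\Phi_d$.

\begin{lem}\label{phi_local}
Let $d$ run through odd integers greater than one.
\begin{enumerate}
\item The degree of $\Phi_d$ is even and at most $d^2$.
\item If $n$ is an odd prime, the $\Phi_d$ with $d < n$ are $n$-integral, and their reductions modulo $n$ are squarefree and pairwise coprime.
\item If $X_0 \in \Z_2$ and $X_0 \equiv 5 \pmod{32}$, then $\Phi_d(X_0)$ and $\Phi_d(5)$ are nonzero and their ratio is a square in $\Q_2$.
\end{enumerate}
\end{lem}
\begin{proof}
The number of points of exact order $d$ is $4\deg\Phi_d$. It is divisible by $\ell^2-1$ for each prime $\ell \mid d$, hence by $8$, and this gives (1). Reduction modulo $n$ is injective on the torsion of $E_{-1}$ of order prime to $n$, which gives (2).

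For (3), note that doubling permutes the roots of $\Phi_d$ by
\[
\xi \mapsto \xi' = \frac{(1+\xi)^4}{16\,\xi(1-\xi)^2}\,.
\]
If $\ord_2(1-\xi) > 1$ then $\ord_2(\xi') < 0$, and if $\ord_2(\xi) < 0$ then $\ord_2(\xi') = \ord_2(\xi) - 4$. Since there are finitely many roots, each has $\ord_2(1-\xi) \leq 1$. Then $\ord_2(5-\xi) \leq 1$, so $(X_0-\xi)/(5-\xi) \equiv 1 \pmod{16}$. Take the product over $\xi$.
\end{proof}

\section{A linear equation in primes}\label{primes}
We need to solve a ternary equation in primes which lie in progressions with a large modulus. Results of this kind go back to Liu and Tsang \cite{liu-tsang}. We only require an unbounded set of scales, so we can avoid exceptional zeros by a device of Maier \cite{maier} and give a short proof.

By Page's theorem \cite[Ch. 14]{davenport} there is a constant $c_1 > 0$ such that, for $Z \geq 3$, the $L$-functions of the real primitive characters of conductor at most $Z$ have between them at most one real zero greater than $1 - c_1/\log Z$. We call $Z$ \emph{good} if they have no real zero greater than $1 - c_1/(2\log Z)$.

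\begin{lem}\label{good}
There are arbitrarily large good numbers.
\end{lem}
\begin{proof}
Suppose $Z_0$ is not good, and let $\beta < 1$ be the zero responsible. Define $Z > Z_0$ by $\beta = 1 - c_1/(2\log Z)$. Page's theorem for $Z$ shows that there is no larger zero, so $Z$ is good.
\end{proof}

\begin{thm}[Gallagher]\label{gallagher}
There are $c_2, c_3 > 0$ such that if $Z$ is good, $\exp(\sqrt{\log x}) \leq Z \leq x^{c_2}$ and $x/Z \leq y \leq x$, then
\[
\sum_{\chi}\Big|\sum_{x < p \leq x+y}\chi(p)\log p - \delta_\chi y\Big| \ll y\exp\left(-c_3\frac{\log x}{\log Z}\right).
\]
Here $\chi$ runs over the primitive characters of conductor at most $Z$, and $\delta_\chi$ is $1$ for the trivial character and $0$ otherwise.
\end{thm}
\begin{proof}
This is \cite[Theorem 7]{gallagher}. An exceptional zero $\beta$ contributes a further term of size at most $yx^{\beta-1}$ there, which is absorbed by the right side when $Z$ is good.
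\end{proof}

\begin{thm}[Vinogradov, Vaughan]\label{vinogradov}
Write $e(\theta) = e^{2\pi i\theta}$. If $|\theta - l/q| \leq q^{-2}$ and $\gcd(l,q) = 1$, then
\[
\sum_{p \leq x}e(p\theta)\log p \ll \left(xq^{-1/2} + x^{4/5} + (xq)^{1/2}\right)(\log x)^4\,.
\]
\end{thm}
\begin{proof} See \cite[Ch. 25]{davenport}. \end{proof}

For the rest of the paper $Z$ is a sufficiently large good number, and
\[
N = \left\lceil Z^{C\log\log Z}\right\rceil, \qquad\text{where } C = 20/c_3\,.
\]

\begin{prop}\label{three_primes}
For $j = 1,2,3$ let $W_j$ and $r_j$ be coprime positive integers, both at most $Z^{1/10}$, with $W_j$ even. Then there are integers $t_j \in (N, 4N]$ such that $t_1 + t_2 = t_3$ and each $W_jt_j + r_j$ is prime.
\end{prop}
\begin{proof}
Put $L = \log N$ and $U(\eta) = \sum_{N < t \leq 4N}e(t\eta)$. For $(W,r) = (W_j,r_j)$ put
\[
S_j(\theta) = \frac{\varphi(W)}{W}\sum_{\substack{N < t \leq 4N \\ Wt+r \text{ prime}}}e(t\theta)\log(Wt+r)\,.
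\]
We must show that $\int_0^1 S_1S_2\overline{S_3}\,d\theta \neq 0$.

First suppose that
\begin{equation}\label{near}
\theta = l/q + \eta, \qquad \gcd(l,q) = 1, \qquad q \leq Z^{1/2}, \qquad |\eta| \leq Z^{1/2}/N\,.
\end{equation}
We claim that
\begin{equation}\label{major}
S_j(\theta) = \kappa_j(l,q)U(\eta) + O(NL^{-10}),
\end{equation}
where
\[
\kappa_j(l,q) = \frac{\varphi(W)}{\varphi(Wq)}\sum_{\substack{t \bmod q \\ \gcd(Wt+r,q)=1}}e(lt/q)\,.
\]
Consider the function on $(\Z/Wq\Z)^\times$ which sends $Wt + r$ to $e(lt/q)$ and vanishes off the class of $r$ modulo $W$. In its expansion in Dirichlet characters every coefficient is at most $1/\varphi(W)$ in absolute value, and that of the principal character is $\kappa_j(l,q)/\varphi(W)$. Divide $(N,4N]$ into intervals $I$ with integer endpoints and length $|I| \asymp NZ^{-1/2}L^{-10}$. We have $Wq \leq Z$ and $\exp(-c_3L/\log Z) \leq (\log Z)^{-20} \leq L^{-10}$, so Theorem \ref{gallagher} gives
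\[
\frac{\varphi(W)}{W}\sum_{\substack{t \in I \\ Wt+r\text{ prime}}}e(lt/q)\log(Wt+r) = \kappa_j(l,q)|I| + O(|I|L^{-10})\,.
\]
The case $q = 1$ shows that the weights on $I$ add up to $O(|I|)$. Since $e(t\eta)$ varies by $O(L^{-10})$ on $I$, summing over $I$ proves \eqref{major}.

If a prime $\ell$ divides both $q$ and $W$, the substitution $t \mapsto t + q/\ell$ shows that $\kappa_j(l,q) = 0$. Otherwise the sum defining $\kappa_j$ is a root of unity times a Ramanujan sum. Thus $|\kappa_j(l,q)| \leq 1/\varphi(q)$, and $\kappa_j(l,q) = 0$ unless $q$ is odd and squarefree.

Next suppose that $\theta$ has no representation \eqref{near}, and put $x = 5WN$. Detecting the class of $r$ by additive characters reduces $S_j(\theta)$ to sums over primes at the points $\theta' = (\theta + \nu)/W$ with $\nu \in \Z$. By Dirichlet's theorem there is a reduced fraction $l/q$ with $q \leq xZ^{-1/2}$ and $|q\theta' - l| \leq Z^{1/2}/x$. Here $q > Z^{1/2}$, as otherwise multiplying by $W$ would put $\theta$ in the form \eqref{near}. Theorem \ref{vinogradov} gives $S_j(\theta) \ll xZ^{-1/4}L^4 \ll NL^{-10}$.

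Let $\mathfrak M$ be the set of $\theta$ of the form \eqref{near} with $q \leq L^3$ and $|\eta| \leq L^3/N$. Off $\mathfrak M$ the two estimates give $S_1(\theta) \ll NL^{-2}$, since $\varphi(q) \gg q^{2/3}$ and $U(\eta) \ll 1/|\eta|$. Also $\int_0^1|S_j|^2\,d\theta \ll L\,S_j(0) \ll NL$. So the complement of $\mathfrak M$ contributes $O(N^2/L)$ to the integral. The measure of $\mathfrak M$ is $O(L^9/N)$, so by \eqref{major} it contributes
\[
\Big(\sum_{q \leq L^3}\ \sum_{l \in (\Z/q\Z)^\times}\kappa_1\kappa_2\overline{\kappa_3}(l,q)\Big)\int_{|\eta| \leq L^3/N}U(\eta)^2\overline{U(\eta)}\,d\eta + O(N^2/L)\,.
\]
The last integral is $(2+o(1))N^2$. In the sum the term $q = 1$ equals $1$, and the absolute values of the others add up to at most
\[
\prod_{\ell \geq 3}\left(1 + (\ell-1)^{-2}\right) - 1 \leq e^{\zeta(2)/4} - 1 < 2/3\,.
\]
The proposition follows.
\end{proof}

\section{Determining the Mordell--Weil group}\label{rank}
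Over a field $F$ of characteristic zero, let $\delta : E_D(F) \rightarrow F^\times/F^{\times2}$ be the homomorphism which sends $T$ to $D$ and any other affine point to its $x$-coordinate \cite[Prop. X.4.9]{aec}. We recall the descent by $2$-isogeny.

\begin{thm}\label{descent}
If $D$ is a nonzero integer, then $\delta(E_D(\Q))$ lies in the group generated by $-1$ and the primes dividing $D$, and the rank $r$ of $E_D(\Q)$ satisfies
\[
2^{r+2} = \#\delta(E_D(\Q))\cdot\#\delta(E_{-4D}(\Q))\,.
\]
\end{thm}
\begin{proof} See \cite[Ch. III]{silverman-tate}. \end{proof}

Since $x$ and $x^2 + D$ differ by a square, every $d \in \delta(E_D(\Q))$ satisfies
\begin{equation}\label{hilb}
(d,-D)_p = 1 \qquad\text{for all } p\,.
\end{equation}

\begin{prop}\label{curves}
Let $b$ be a product of $k \geq 1$ distinct primes $p_1, \dots, p_k \equiv 1 \pmod 8$. Let $\ell_0 \nmid b$ be an odd prime with $32b^2\ell_0 \leq Z^{1/10}$, and let $X_1 \in \F_{\ell_0}\setminus\{0,1\}$. Then there are distinct primes $q_1, q_2, q_3$ between $N$ and $N^2$, with $q_1 + bq_2 = 4q_3$, for which the following holds. Put
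\[
\alpha = q_1q_3, \qquad \beta = bq_2q_3, \qquad D = \alpha\beta, \qquad P = (\alpha, 2\alpha q_3) \in E_D(\Q),
\]
and $X_0 = X(P) = -q_1/(bq_2)$. Then
\begin{enumerate}
\item $X_0 \equiv 5 \pmod{32}$ and $X_0 \equiv X_1 \pmod{\ell_0}$,
\item $4\hat h(P) = \log q_1 + O(1)$, and
\item $E_D(K) = \Z[i]P \oplus \{\O,T\}$ and $E_D(\Q) = \Z P \oplus \{\O,T\}$.
\end{enumerate}
\end{prop}
\begin{proof}
Define a symmetric $k\times k$ matrix $M$ over $\F_2$ as follows. Off the diagonal put $(-1)^{M_{jj'}} = \leg{p_{j'}}{p_j}$. Choose the diagonal entries in turn so that the first $k-1$ leading principal minors are $1$ and the determinant is $0$. The kernel of $M$ is then spanned by a vector $\mathbf v$ with $v_k = 1$. Put $b_0 = \prod_j p_j^{v_j}$.

Let $W = 8b\ell_0$. Choose $r_1, r_2 \in (0,4W)$, prime to $W$, such that
\begin{itemize}
\item $r_1 \equiv 7$ and $br_2 \equiv 5 \pmod{32}$,
\item $r_1 \equiv -X_1$ and $br_2 \equiv 1 \pmod{\ell_0}$,
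\item $r_1$ is a square modulo $p_j$ for $j < k$ but not for $j = k$, and
\item $\leg{r_1r_2b/p_j}{p_j} = (-1)^{M_{jj}}$ for all $j$.
\end{itemize}
Then $r_3 = (r_1 + br_2)/4$ is prime to $W$ and congruent to $3$ modulo $8$. Apply Proposition \ref{three_primes} with $(W_1,W_2,W_3) = (4bW, 4W, bW)$. The primes $q_j = W_jt_j + r_j$ satisfy $q_1 + bq_2 = 4q_3$ and $bq_2 \leq 5q_1$, and they are congruent to $7, 5, 3$ modulo $8$ respectively. This gives (1), and (2) follows from \eqref{height}.

We have arranged that $(p_{j'},D)_{p_j} = (-1)^{M_{jj'}}$ for all $j$ and $j'$. We also have
\begin{equation}\label{bzero}
\leg{b_0}{q_1} = \leg{b_0}{q_2} = \leg{b_0}{q_3} = -1\,.
\end{equation}
For $q_1$ this is quadratic reciprocity, and for $q_3$ it follows from $4q_3 \equiv q_1 \pmod b$. For $q_2$, the relation $(D,D)_{p_j} = 1$ gives $\leg{q_1q_2}{p_j} = (b,D)_{p_j}$, and the product of the right side over $p_j \mid b_0$ is $1$ because $\mathbf v^{\mathrm t}M = 0$.

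Suppose that $d$ is a product of powers of $-1$, $2$, $q_1$ and the $p_j$, and that $(d,D)_{p_j} = 1$ for all $j$. Let $e \in \F_2$ be the exponent of $q_1$ and let $\mathbf f \in \F_2^k$ be the vector of exponents of the $p_j$. Since $-1$ and $2$ are squares modulo each $p_j$, we have $M\mathbf f = (0,\dots,0,e)^{\mathrm t}$. Multiplying by $\mathbf v^{\mathrm t}$ shows that $e = 0$. Hence
\begin{equation}\label{reduced}
d \in \langle -1, 2, b_0\rangle \qquad\text{modulo squares.}
\end{equation}

The group $\delta(E_D(\Q))$ contains $\alpha = \delta(P)$ and $\beta = \delta(P+T)$, and its elements are positive as $D > 0$. Modulo $\alpha$ and $\beta$, any element is represented by a positive divisor $d$ of $q_1b$. By \eqref{hilb} and \eqref{reduced} we have $d \in \{1,b_0\}$, and \eqref{hilb} at $q_1$ excludes $b_0$ by \eqref{bzero}. So this group has order $4$.

Now let $d \in \delta(E_{-4D}(\Q))$. Since $-q_1bq_2 \equiv q_1^2 \pmod{q_3}$, we have $-4D = t^2$ for some $t \in \Q_{q_3}$ of valuation one. Consider a point of $y^2 = x(x^2+t^2)$ over $\Q_{q_3}$ with $x \neq 0$. As $q_3 \equiv 3 \pmod 4$, the valuation of $x^2+t^2$ is even, and so is that of $x$. Then $x$ and $t$ have different valuations, so $x^2+t^2$ is a square, and so is $x$. Thus $d$ is a square in $\Q_{q_3}$. Multiplying by $\delta(T) = -4D$ if necessary, we may take $d$ to be a divisor of $2q_1b$. By \eqref{hilb} for $E_{-4D}$ and \eqref{reduced} we have $d = (-1)^{e_1}2^{e_2}b_0^{e_3}$, and $d$ is a square modulo each of $q_1, q_2, q_3$. By \eqref{bzero} these three conditions read
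\[
e_1 + e_3 \equiv e_2 + e_3 \equiv e_1 + e_2 + e_3 \equiv 0 \pmod 2\,,
\]
so $d = 1$. Therefore $\delta(E_{-4D}(\Q))$ has order $2$, and $E_D(\Q)$ has rank one by Theorem \ref{descent}.

The curve $E_D$ is its own quadratic twist by $-1$, so $E_D(K)$ has rank one over $\Z[i]$. At a prime of $K$ above $q_j$, for $j = 1,2$, the valuation of $D$ is one and the reduction is cuspidal. The local points with nonsingular reduction form a pro-$q_j$ group, and it has index two because $x(Q+T) = D/x(Q)$. Hence the torsion subgroup is $\{\O,T\}$, and $E_D(K) = \Z[i]G \oplus \{\O,T\}$ for some $G$.

Over $K$ we have $\delta(iQ) = \delta(Q)$, and so $\delta(\mu Q) = \delta(Q)^{\Nm\mu}$. The classes of $\alpha$ and $D$ remain independent in $K^\times/K^{\times2}$. It follows that, after adding $T$ to $G$ if necessary, $P = \mu G$ with $\mu$ odd and $\delta(G) = \alpha$. Then $X(G) = X_0w^4$ for some $w \in K^\times$. This number has nonzero valuation at the inert prime $q_1$, so $h(X(G)) \geq \log q_1$. By \eqref{height} and (2), $\Nm\mu = \hat h(P)/\hat h(G) < 2$. Thus $\mu$ is a unit, which proves (3) over $K$. Taking invariants under complex conjugation gives (3) over $\Q$.
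\end{proof}

\section{Examples}\label{examples}
The smallest cases of Propositions \ref{norm_inert} and \ref{norm_split} can be checked by hand.

\begin{example}
Let $n = 3$. Then
\begin{align*}
\Phi_3 &= (X-1)^2 - 3(2/3)^2,\\
\Theta_3 &= \left((X+3)^2 - 3\cdot2^2\right)\left((X^2-14X+1)^2 - 3(8X)^2\right).
\end{align*}
The point $Q = (-1,1)$ on $y^2 = x^3 - 2x$ has infinite order, and
\[
y(-3Q) = -\frac{239}{2197} = \left(\frac{35}{169}\right)^2 - 3\left(\frac{38}{169}\right)^2.
\]
By induction the conic bundle $u^2 - 3v^2 = y$ has a soluble fibre over $(-3)^jQ$ for every $j \geq 0$.
\end{example}

\begin{example}
Let $n = 5$ and $\pi = -1+2i$. Then $\xi_1 = -1/\pi$, and with $S^2 = -\pi X$ we have
\[
\rho(X) = \frac{X+\pi}{1+\pi X} = \frac1\pi\cdot\frac{(\pi+S)(\pi-S)}{(1+S)(1-S)}\,.
\]
\end{example}

\section{Surfaces over $\Q(i)$, split multipliers}\label{split}

\begin{proof}[Proof of Theorem \ref{thm_gauss}]
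Let $b$ be the product of the first $k$ primes $p_1, \dots, p_k$ congruent to $1$ modulo $8$, where $k$ is as large as possible subject to $96b^2 \leq Z^{1/10}$. Then $k \asymp \log Z/\log\log Z$. Apply Proposition \ref{curves} with $\ell_0 = 3$ and $X_1 = 2$.

The points $Q \in E_D(K)$ with $\delta(Q) = \alpha$ are exactly the $\mu P$ with $\mu$ odd. For such $\mu$ write $x(\mu P) = \alpha w_\mu^2$, which determines $w_\mu \in K^\times$ up to sign. If $p_j \nmid \Nm\mu$, then $w_\mu$ is a unit at both primes $\p$ above $p_j$. Indeed, $P$ reduces modulo $\p$ to a nonzero point of the smooth locus of $y^2 = x^3$, which is a group of exponent $p_j$. So $\overline\mu\mu P$ has nonzero smooth reduction, and hence so has $\mu P$.

Say that $\mu$ \emph{matches} a vector $(\varepsilon_j) \in \{\pm1\}^k$ if
\[
\leg{\Nm w_\mu}{p_j} = \varepsilon_j \qquad\text{for all $j$ such that } p_j \nmid \Nm\mu\,.
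\]
There are at most $9\cdot2^{k/2}$ odd $\mu$ with $\Nm\mu \leq 2^{k/2}$. Since $p_j \geq 17$, the norm of each is divisible by at most $k/8$ of the $p_j$, so each matches at most $2^{k/8}$ vectors. As $9\cdot2^{5k/8} < 2^k$, we can fix a vector $(\varepsilon_j)$ which none of them matches.

By Linnik's theorem \cite[Ch. 18]{ik} there is a prime $n \leq b^{O(1)}$ such that $n \equiv 5 \pmod 8$ and $\leg{n}{p_j} = \varepsilon_j$ for all $j$. Write $n = \Nm\pi$, let $\epsilon$ be the unit of Proposition \ref{norm_split}, and put
\[
a = \epsilon\pi D, \qquad A = \alpha\pi^4, \qquad B = \beta\,.
\]
Then $N \leq H \leq N^{O(1)}$, and $a$ has valuation one at each prime above $b$. The surface $V$ is given by
\begin{equation}\label{surface}
z^2 = \alpha w^4 + \beta, \qquad w = \pi(u^2 - av^2)\,.
\end{equation}
Neither $\alpha$ nor $\beta$ is a square in $K$, so the curve of genus one defined by the first equation has no $K$-point with $w = 0$ or $w = \infty$. As $a$ is not a square, every $K$-point of the projective conic bundle is a solution of \eqref{surface}.

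By Proposition \ref{norm_split} we have $x(\pi P) = \alpha w^2$ for some $w$ of the form $\pi(u^2-av^2)$. Taking $z = y(\pi P)/(\alpha w)$ gives a point of $V(K)$.

Conversely, take any solution of \eqref{surface} in $K$. Then $(\alpha w^2, \alpha wz)$ lies in $E_D(K)$, so $w = \pm w_\mu$ for some odd $\mu$. Suppose that $p_j \nmid \Nm\mu$ and let $\p$ lie above $p_j$. Since $u^2 - av^2$ is a unit at $\p$ and $\ord_\p(a) = 1$, it is a square modulo $\p$. Thus $\leg{w}{\p} = \leg{\pi}{\p}$. Multiplying over the two primes above $p_j$ gives
\[
\leg{\Nm w_\mu}{p_j} = \leg{n}{p_j} = \varepsilon_j\,.
\]
So $\mu$ matches $(\varepsilon_j)$, and therefore $\Nm\mu > 2^{k/2}$.

We have $X(\mu P) = X_0w^4$. By \eqref{height} and Proposition \ref{curves}(2),
\[
4h(w) \geq h(X(\mu P)) - h(X_0) = 4(\Nm\mu - 1)\hat h(P) + O(1) \gg 2^{k/2}\log N\,.
\]
On the other hand $h(w) \leq 2h(u) + 2h(v) + O(\log N)$. For large $Z$ it follows that $h(u,v,z) \geq 2^{k/2}$. Finally
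\[
k \gg \frac{\log N}{(\log\log Z)^2} \gg \frac{\log H}{(\log\log H)^2}\,.
\]
By Lemma \ref{good} we may let $Z$ tend to infinity, which gives infinitely many surfaces.
\end{proof}

\section{Surfaces over $\Q$, inert multipliers}\label{inert}
The field $\Q(\sqrt n)$ of Proposition \ref{norm_inert} has only one odd ramified prime, so the argument of the last section would give only one sign. We obtain many signs by starting from a multiple $m_0P$, where $m_0$ has many divisors, and applying reciprocity to each factor $\Phi_d$ of \eqref{ymult} separately.

Let $m_0$ be the product of the first $s$ odd primes, and put
\[
J = 2^{s-1}, \qquad Y = e^{J/40}\,,
\]
where $s$ is as large as possible subject to $64\cdot17^2e^{2J} \leq Z^{1/10}$. Then $J \asymp \log Z$ and $\log m_0 \sim s\log s$, so $m_0 \leq Y$. Fix a prime $n \equiv 3 \pmod 8$ between $e^{2J}$ and $2e^{2J}$, and for odd $d > 1$ put $\eta_d = (\Phi_d(5), n)_2$.

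Let $\mathcal M$ be the set of odd positive integers $m \leq Y$ other than $m_0$. For $m \in \mathcal M$ there are at least $J$ positive integers which divide exactly one of $m$ and $m_0$. Indeed, if some prime factor $\ell$ of $m_0$ does not divide $m$, take the divisors of $m_0$ which are multiples of $\ell$. Otherwise $m_0 \mid m$, and some prime power $\ell^e$ divides $m$ but not $m_0$; take the numbers $\ell^ed$ with $d \mid m_0$ and $\ell \nmid d$. Fix a set $\Delta_m$ of exactly $J$ such integers. They are odd, greater than one and at most $Y$.

\begin{lem}\label{weil}
There is an $X_1 \in \F_n\setminus\{0,1\}$, not a root of any $\Phi_d$ with $d \leq Y$, such that for every $m \in \mathcal M$ more than $J/4$ of the $d \in \Delta_m$ satisfy
\[
\leg{\Phi_d(X_1)}{n} = -\eta_d\,.
\]
\end{lem}
\begin{proof}
Weil's bound states that $\left|\sum_{t \in \F_n}\leg{f(t)}{n}\right| \leq \sqrt n\deg f$ if $f \in \F_n[X]$ is squarefree and not constant \cite[Ch. 11]{ik}. Expanding the product and using Lemma \ref{phi_local}, we find
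\[
\sum_{t\in\F_n}\ \prod_{d\in\Delta_m}\left(1 + \frac{\eta_d}{2}\leg{\Phi_d(t)}{n}\right) \leq n + (3/2)^JJY^2\sqrt n \leq 2n\,.
\]
Every term of the sum is positive. If $t$ is not a root of any of these $\Phi_d$ and fails the condition for $m$, its term is at least $(3/2)^{3J/4}(1/2)^{J/4} > e^{J/8}$. The number of $t$ to be avoided is therefore at most $2nYe^{-J/8} + Y^3 + 2$, which is less than $n$.
\end{proof}

Apply Proposition \ref{curves} with $b = 17$, $\ell_0 = n$ and this $X_1$.

\begin{prop}\label{insoluble}
If $m \in \mathcal M$, then neither of the numbers $\pm y(m_0P)y(mP)$ is a norm from $\Q(\sqrt n)$.
\end{prop}
\begin{proof}
For each odd prime $\ell$ fix a place of $\Qbar$ above it. Let $d_\ell$ be the order of the reduction at this place of the point of $E_{-1}(\Qbar)$ which corresponds to $P$. If $\ell \mid D$ then $X_0$ reduces to $0$, $1$ or $\infty$, so $d_\ell \leq 2$.

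Call $d \in \Delta_m$ \emph{exceptional} if, for some prime $\ell \mid mm_0$, the prime-to-$\ell$ part of $d$ is either $1$ or the prime-to-$\ell$ part of $d_\ell$. The number of exceptional $d$ is at most
\[
\sum_{\ell \mid mm_0}2\left(\ord_\ell(mm_0) + 1\right) \leq 4\log(mm_0) \leq 8\log Y = J/5\,.
\]
By Lemma \ref{weil} we can fix a $d \in \Delta_m$ which is not exceptional and satisfies $(\Phi_d(X_0),n)_n = -\eta_d$. By Lemma \ref{phi_local}(3) we have $(\Phi_d(X_0),n)_2 = \eta_d$, and the symbol at the real place is $1$. Hilbert reciprocity therefore provides an odd prime $\ell$, inert in $\Q(\sqrt n)$, such that $\ord_\ell(\Phi_d(X_0))$ is odd. We will show that $\ord_\ell(y(m_0P)y(mP))$ is odd, which proves the proposition.

Let $d'$ be the prime-to-$\ell$ part of $d$. Since $d$ divides $mm_0$ and is not exceptional, $d' > 1$. Each point of order $d$ on $E_{-1}$ thus reduces to a nonzero point, whose order is odd and has prime-to-$\ell$ part $d'$. In particular the roots of $\Phi_d$ are integral at $\ell$. As $\deg\Phi_d$ is even and $\ord_\ell(\Phi_d(X_0))$ is odd, $X_0$ must be integral at $\ell$ and congruent to one of these roots. Hence $d_\ell$ is odd with prime-to-$\ell$ part $d'$. It follows that $\ell \nmid D$. It also follows that $\ell \nmid mm_0$, because $d$ is not exceptional. Then $\ell \nmid d$, and so $d_\ell = d$.

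Let $m'$ be $m$ or $m_0$. Reduction at $\ell$ is injective on $E_{-1}[2m']$. So the roots of $\Theta_{m'}$ and of the $\Phi_e$ with $e \mid m'$ are integral at $\ell$, and among them only roots of $\Phi_d$ can be congruent to $X_0$. Both $m'$ and $y(P) = 2\alpha q_3$ are units at $\ell$. By \eqref{ymult},
\[
\ord_\ell(y(m'P)) = \begin{cases} -3\,\ord_\ell(\Phi_d(X_0)), & d \mid m',\\ 0, & d \nmid m'. \end{cases}
\]
Since $d$ divides exactly one of $m$ and $m_0$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_rat}]
Let $r \in \{1,3,5,7\}$ be congruent to $5m_0$ modulo $8$, and put
\[
a = n, \qquad \lambda = y(m_0P), \qquad R = rP\,.
\]
By Proposition \ref{curves}(3), as $Q$ runs through $E_D(\Q)$ the point $8Q+R$ runs through the multiples $mP$ with $m \equiv 5m_0 \pmod 8$. None of them is torsion, and none has $m = \pm m_0$. The fibre over $Q$ is soluble exactly when $y(m_0P)y(mP)$ is a norm from $\Q(\sqrt n)$.

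Since $-n \equiv 5 \pmod 8$, the value $m = -nm_0$ occurs, and its fibre is soluble by Proposition \ref{norm_inert} applied to $m_0P$. So $V$ has a rational point.

By Proposition \ref{insoluble}, every soluble fibre has $|m| > Y$. For such a fibre $Q$ is $jP$ or $jP + T$ with $|j| > (Y-7)/8$. By \eqref{height} and Proposition \ref{curves}(2),
\[
2h(x(Q)) \geq h(X(Q)) - \log D \gg Y^2\log N\,.
\]
For large $Z$ this gives $\log h(x(Q)) \geq 2\log Y = 2^s/40$.

It remains to bound $H$. We have $H \geq N$ and $\log N \ll s2^s$. The heights of $D$, $a$ and $R$ are $O(\log N)$, and $h(\lambda) \ll m_0^2\log N$ by \eqref{height}. Hence $\log\log H \leq 3s\log s$ for large $Z$, and so
\[
s \geq \frac{\log\log H}{3\log\log\log H}\,.
\]
As $(\log 2)/3 > 1/5$, we obtain $2^s/40 \geq (\log H)^{1/(5\log\log\log H)}$ for large $Z$. Lemma \ref{good} again gives infinitely many surfaces.
\end{proof}

\end{document}
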